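\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PR}{\mathbb{P}}
\newcommand{\mean}{\mathbb{E}}
\newcommand{\Pa}{\overline{\mathbb{P}}}
\newcommand{\Ea}{\overline{\mathbb{E}}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathbf{D}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\title{A short proof of the Invariance Principle for symmetric Diffusions
in a degenerate ergodic Random Medium, under first moments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
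Chiarini and Deuschel used Moser's iteration to prove a quenched invariance
principle for the diffusion generated by $\nabla\cdot(a^\omega\nabla\,)$ in a
stationary ergodic medium, when $a$ and $a^{-1}$ have moments of orders $p$ and
$q$ with $1/p+1/q<2/d$. We give a short proof of their theorem, including the
convergence of the quenched covariance. It needs only $p=q=1$, in every
dimension. A maximal inequality bounds the corrector when the environment seen
from the particle lies in a fixed good set, and time reversal controls the
excursions away from that set.
\end{abstract}

\section{Description of the Main Result}

Consider the diffusion on $\R^d$ with formal generator
\[
L^\omega u(x)=\nabla\cdot(a^\omega(x)\nabla u(x)),\qquad a^\omega(x):=a(\tau_x\omega).
\]
Here $\{\tau_x\}_{x\in\R^d}$ is a jointly measurable, measure preserving and
ergodic group of transformations of a probability space
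$(\Omega,\mathcal G,\mu)$, and $a$ is a random symmetric $d\times d$ matrix. We
suppose that there are positive finite random variables $\lambda,\Lambda$ with
the following properties:
\begin{itemize}
\item[$(a.1)$] $\lambda|\xi|^2\le\langle a\xi,\xi\rangle\le\Lambda|\xi|^2$ for
all $\xi\in\R^d$, $\mu$-almost surely;
\item[$(a.2)$] $\mean_\mu[\Lambda]<\infty$ and $\mean_\mu[\lambda^{-1}]<\infty$;
\item[$(a.3)$] $x\mapsto\Lambda(\tau_x\omega)+\lambda^{-1}(\tau_x\omega)$
belongs to $L^\infty_{loc}(\R^d)$, $\mu$-almost surely.
\end{itemize}
Let $(\E^\omega,\F^\omega)$ be the closure in $L^2(\R^d,dx)$ of the form
\[
\E^\omega(u,v):=\int_{\R^d}\langle a^\omega\nabla u,\nabla v\rangle\,dx,
\qquad u,v\in C_0^\infty(\R^d).
\]
Thanks to $(a.3)$, the associated minimal diffusion $(X_t,\PR^\omega_x)$ is
defined for every starting point $x$.

For uniformly elliptic media, the invariance principle goes back to Papanicolaou
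and Varadhan \cite{PV}, Osada \cite{Os} and Kozlov \cite{Ko}. Chiarini and
Deuschel \cite[Theorem 1.1]{CD} proved it under $(a.1)$, $(a.3)$ and
\begin{equation}\label{eq:pq}
\mean_\mu[\Lambda^p]+\mean_\mu[\lambda^{-q}]<\infty
\quad\text{for some } p,q\in[1,\infty] \text{ with } 1/p+1/q<2/d .
\end{equation}
Following Fannjiang and Komorowski \cite{FK} and Andres, Deuschel and Slowik
\cite{ADS}, they show by Moser's iteration that the corrector is uniformly
sublinear. For random walks among random conductances, Bella and Sch\"affner
\cite{BS1} deduced uniform sublinearity from a local bound for harmonic functions
alone, and replaced $2/d$ by $2/(d-1)$. The continuum form of that bound is in
\cite{BS2}, and its proof is again an iteration. This route cannot go much
further. Beyond the threshold $2/(d-1)$ the corrector on the lattice need not be
uniformly sublinear \cite{BCKW}, and for $d\ge3$ local boundedness fails already
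at the threshold \cite{AAKT}.

First moments have nevertheless been expected to suffice; see the introduction of
\cite{CD} and the survey \cite{An}. This was proved by Biskup \cite{Bi} on
$\mathbb Z^d$ for $d\le2$, and by Ba and Mathieu \cite{BM} for periodic
potentials. On $\mathbb Z^2$, moments of order less than one are not enough
\cite{BBT}. We prove the following statement.

\begin{theorem}\label{thm:main}
Assume $(a.1)$, $(a.2)$ and $(a.3)$. There is a deterministic positive definite
matrix $\D=[\mathbf d_{ij}]$ such that, for $\mu$-almost all $\omega$, the
minimal diffusion is conservative and:
\begin{itemize}
\item[(i)] $\displaystyle\lim_{t\to\infty}\frac1t\,\mean_0^\omega[X^i_tX^j_t]
=\mathbf d_{ij}$ for $i,j=1,\dots,d$;
\item[(ii)] under $\PR_0^\omega$, the law of $(\epsilon X_{t/\epsilon^2})_{t\ge0}$
on $C([0,\infty),\R^d)$ converges weakly, as $\epsilon\to0$, to the law of a
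Brownian motion with covariance matrix $\D$.
\end{itemize}
\end{theorem}

Since \eqref{eq:pq} implies $(a.2)$, this contains \cite[Theorem 1.1]{CD}. To our
knowledge, the case of first moments in a general ergodic medium was open for
$d\ge3$.

\paragraph{Description of the method.}
As usual we write $X_t=M_t+\chi(X_t,\omega)$, where $M$ is a martingale and
$\chi$ is the corrector. Both parts of the theorem follow from
\begin{equation}\label{eq:goal}
\lim_{t\to\infty}\frac1t\,\mean_0^\omega\Bigl[\sup_{s\le t}|\chi(X_s,\omega)|^2\Bigr]=0,
\qquad\mu\text{-a.s.}
\end{equation}
We obtain \eqref{eq:goal} from two observations, without ever estimating the
supremum of $\chi$ over a ball.

First, $\nabla\chi$ is by construction close in $L^1(\mu)$ to the gradient of a
bounded function. Let $G\subset\Omega$ be the set where the maximal function of
the difference is small. Then $G$ has probability close to one, and
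$|\chi(x,\omega)|\le K+\delta|x|$ as soon as both $\omega$ and $\tau_x\omega$ are
in $G$.

Second, cut the path at the integer times at which $\tau_{X_n}\omega\in G$. Such
an excursion, read backwards, is again an excursion. The forward-backward
martingale decomposition then shows that the oscillation of $\chi$ along an
excursion is square integrable, whatever the geometry of $G$. Hence the largest
oscillation before time $t$ is $o(\sqrt t)$.

These two steps replace the weighted Sobolev and energy inequalities, the two
iterations, the compactness argument for averaged sublinearity and the exit time
estimate of \cite{CD}.

\begin{remark}
The separate ingredients are not new. Lemma \ref{lem:twopoint} is a known
pointwise inequality, see Bojarski and Haj\l asz \cite{BH}. The forward-backward
decomposition is due to Lyons and Zheng \cite{LZ} and is a familiar tool for
tightness under a stationary law. The last step of Lemma \ref{lem:excursion} is
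the argument behind Kac's return time formula \cite{Ka}. Good points for the
corrector were used by Berger and Biskup \cite{BB}. Mathieu \cite{Ma} and Biskup
and Prescott \cite{BP} observe a walk on a good subset, which for them is a
percolation cluster with small holes. Ba and Mathieu \cite{BM} estimate the
corrector along the path, by means of a heat kernel bound. What we add is the
combination of a good set defined by a maximal function with an excursion bound
that holds for every set.
\end{remark}

\begin{remark}
As in \cite{CD}, assumption $(a.3)$ and the classical local theory of uniformly
elliptic operators are used to define the process at every point and to choose
continuous versions, see (F1) and (F2) below. This use is qualitative. No
constant from that theory enters our estimates.
\end{remark}

Section \ref{sec:det} contains the two inequalities on which the proof rests, for
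a fixed coefficient field. Sections \ref{sec:env} and \ref{sec:corr} give the
standard constructions of the environment process and of the corrector, with
proofs, so that no result of \cite{CD} is needed. In Section \ref{sec:proof} we
prove \eqref{eq:goal} and Theorem \ref{thm:main}.

\section{A pointwise inequality and an excursion inequality}\label{sec:det}

\subsection{Notation and Classical Facts}

In this section $a(x)$ is a deterministic, measurable, symmetric matrix field,
which is bounded and uniformly elliptic on every ball. We write $B_r(x)$ for open
balls, $B_r:=B_r(0)$, and $\fint$ for averages. For $u\in H^1_{loc}(\R^d)$ put
$\Gamma(u):=\langle a\nabla u,\nabla u\rangle$. If $u$ is vector valued, then
$\Gamma(u)$ and $|\nabla u|^2$ are summed over its components. We call $u$
\emph{harmonic} if $\int\langle a\nabla u,\nabla\phi\rangle\,dx=0$ for all
$\phi\in C_0^\infty(\R^d)$. We use the following two local facts.
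\begin{itemize}
\item[(F1)] The minimal diffusion $(X_t,\PR_x)$, $x\in\R^d$, has lifetime
$\zeta>0$ and a symmetric, strictly positive transition density $p_t(x,y)$. This
density is the increasing limit of the continuous Dirichlet heat kernels of balls
exhausting $\R^d$. See \cite{Ar,Ic}.
\item[(F2)] Harmonic functions have continuous versions
\cite[Theorem 8.24]{GT}.
\end{itemize}
Suppose now that $X$ is conservative, and set $\PR_m:=\int\PR_x\,dx$. Let $r_n$
be the time reversal of paths on $[0,n]$, that is, $X_t\circ r_n=X_{n-t}$. Since
$p_t$ is symmetric, $r_n$ preserves $\PR_m$ on such paths. For a continuous
$u\in H^1_{loc}(\R^d)$, the theory of Dirichlet forms provides two more facts.
\begin{itemize}
\item[(F3)] (Fukushima.) The martingale part $N$ of $u(X)$ is, under $\PR_x$ for
almost every $x$, a continuous local martingale with $N_0=0$ and
$\langle N\rangle_t=2\int_0^t\Gamma(u)(X_s)\,ds$. If $u$ is harmonic, then
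$N_t=u(X_t)-u(X_0)$.
\item[(F4)] (Lyons and Zheng.) For each $n$, $\PR_m$-almost everywhere,
\[
u(X_t)-u(X_0)=\tfrac12N_t-\tfrac12(N_n-N_{n-t})\circ r_n,\qquad0\le t\le n.
\]
\end{itemize}
For $u$ with compact support these are Theorems 5.2.2, 5.2.3, 5.4.1 and 5.7.1 of
\cite{FOT}. The general case follows by multiplying $u$ by a cutoff and stopping
on exit from large balls. For smooth $a$ and $u$ one has
$N_t=u(X_t)-u(X_0)-\int_0^t\nabla\cdot(a\nabla u)(X_s)\,ds$, and (F4) just says
that the drift integrals cancel.

\subsection{The pointwise inequality}

Let $\mathcal Mg(x):=\sup_{r>0}\fint_{B_r(x)}|g|$ be the maximal function of $g$.

\begin{lemma}\label{lem:twopoint}
If $u\in H^1_{loc}(\R^d;\R^k)$ is continuous, then for every $x\in\R^d$
\[
|u(x)-u(0)|\le2^{d+1}|x|\,\bigl(\mathcal M\nabla u(0)+\mathcal M\nabla u(x)\bigr).
\]
\end{lemma}

\begin{proof}
For $0<s<1$, integration along rays gives
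\[
\fint_{B_r}|u(z)-u(sz)|\,dz\le r\int_s^1\Bigl(\fint_{B_{tr}}|\nabla u|\Bigr)dt,
\]
first for smooth $u$ and then, by mollification, in general. Letting $s\to0$ we
get $\fint_{B_r}|u-u(0)|\le r\,\mathcal M\nabla u(0)$, and the same holds around
any other center. For $r=|x|>0$ we have $B_r\subset B_{2r}(x)$, so that
\[
|u(x)-u(0)|\le\fint_{B_r}|u-u(0)|+2^d\fint_{B_{2r}(x)}|u-u(x)|
\le r\,\mathcal M\nabla u(0)+2^{d+1}r\,\mathcal M\nabla u(x).\qedhere
\]
\end{proof}

\subsection{The excursion inequality}

For a Borel set $A\subset\R^d$ and a ball $B$ define
\[
T_A:=\inf\{n\in\{1,2,\dots\}:X_n\in A\},\qquad
\sigma_B:=\inf\{t\ge0:X_t\notin B\}.
\]
The point of the next lemma is that its right hand side does not depend on $A$.

\begin{lemma}\label{lem:excursion}
Let $X$ be conservative and let $u\in H^1_{loc}(\R^d;\R^k)$ be continuous. Then
\begin{equation}\label{eq:excursion}
\int_A\mean_x\Bigl[\sup_{t\le T_A}|u(X_t)-u(x)|^2;\ T_A<\sigma_B\Bigr]dx
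\le18\int_B\Gamma(u)\,dx.
\end{equation}
\end{lemma}

\begin{proof}
By summing over components we may take $k=1$. Put $N^*_t:=\sup_{s\le t}|N_s|$. By
(F4),
\[
\sup_{t\le n}|u(X_t)-u(X_0)|\le\tfrac12N_n^*+N_n^*\circ r_n .
\]
The event $\{X_0\in A,\ T_A=n<\sigma_B\}$ can be written as
\[
E_n=\{X_0,X_n\in A;\ X_1,\dots,X_{n-1}\notin A;\ X_t\in B\text{ for all }t\le n\},
\]
so it is invariant under $r_n$. Therefore $N^*_n$ and $N_n^*\circ r_n$ have the
same norm in $L^2(E_n,\PR_m)$, and
\[
\mean_m\Bigl[\sup_{t\le n}|u(X_t)-u(X_0)|^2;E_n\Bigr]
\le\tfrac94\,\mean_m\bigl[(N_n^*)^2;E_n\bigr].
\]
Sum over $n\ge1$, then use Doob's inequality and (F3). With $g:=1_B\Gamma(u)$,
the left hand side of \eqref{eq:excursion} is at most
\[
\tfrac94\,\mean_m\bigl[(N^*_{T_A\wedge\sigma_B})^2;X_0\in A\bigr]
\le18\,\mean_m\Bigl[\int_0^{T_A}g(X_s)\,ds;\ X_0\in A\Bigr].
\]
Let $h(x):=\mean_x\int_0^1g(X_s)\,ds$, so that $\int h\,dx=\int g\,dx$. By the
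Markov property and a second time reversal, the last expectation equals
\[
\sum_{n\ge0}\mean_m\bigl[h(X_n);\ X_0\in A,\ X_1,\dots,X_n\notin A\bigr]
=\sum_{n\ge0}\mean_m\bigl[h(X_0);\ X_0,\dots,X_{n-1}\notin A,\ X_n\in A\bigr].
\]
The events on the right are disjoint. Hence the sum is at most
$\int h\,dx=\int_B\Gamma(u)\,dx$.
\end{proof}

\section{The Diffusion in Random Environment}\label{sec:env}

From now on $(a.1)$--$(a.3)$ are in force. Whenever a translation invariant
property holds almost surely, we remove from $\Omega$ the invariant null set on
which it fails. In particular, every $a^\omega$ is as in Section \ref{sec:det}.
The density $p^\omega_t(x,y)$ is jointly measurable, because the Dirichlet heat
kernels in (F1) are continuous and their semigroups are limits of Galerkin
approximations. It also follows from (F1) that
\begin{equation}\label{eq:transl}
p_t^{\tau_z\omega}(x,y)=p_t^\omega(x+z,y+z),
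\end{equation}
so the law of $X-z$ under $\PR_z^\omega$ is $\PR_0^{\tau_z\omega}$.

\subsection{Non-explosion}

\begin{proposition}\label{prop:cons}
For $\mu$-almost all $\omega$ we have $\PR_x^\omega(\zeta=\infty)=1$ for all
$x\in\R^d$.
\end{proposition}

\begin{proof}
Let $\kappa(\omega):=\PR_0^\omega(\zeta\le1)$, so that
$\int p_1^\omega(x,y)\,dy=1-\kappa(\tau_x\omega)$. Take a nonzero
$u\in C_0^\infty(\R^d)$. The spectral theorem with $s\ge1-e^{-s}$, followed by
$2u(x)u(y)\le u(x)^2+u(y)^2$, gives
\[
\E^\omega(u,u)\ge\int u^2\,dx-\iint u(x)u(y)p_1^\omega(x,y)\,dx\,dy
\ge\int u(x)^2\kappa(\tau_x\omega)\,dx.
\]
Thus $\mean_\mu[\kappa]\int u^2\le\mean_\mu[\Lambda]\int|\nabla u|^2$. Replacing
$u$ by $u(\cdot/R)$ and letting $R\to\infty$ shows that $\mean_\mu[\kappa]=0$.
So, almost surely, $\kappa(\tau_y\omega)=0$ for almost every $y$. For such
$\omega$, all $x$ and all $s>0$,
\[
\PR^\omega_x(s<\zeta\le s+1)=\int p_s^\omega(x,y)\kappa(\tau_y\omega)\,dy=0.\qedhere
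\]
\end{proof}

\subsection{Environment Process}

On pairs $(\omega,X)$ consider the probability
$\Pa:=\mu(d\omega)\,\PR_0^\omega(dX)$, with expectation $\Ea$. The environment
process and the time shifts are
\[
\psi_t:=\tau_{X_t}\omega,\qquad\theta_t(\omega,X):=(\psi_t,\,X_{t+\cdot}-X_t).
\]
Besides Birkhoff's theorem we use Hopf's ergodic theorem \cite{Ho,Kr}: if a Markov
kernel $Q$ preserves the probability $\mu$ and $f\in L^1(\mu)$, then
$\frac1n\sum_{j<n}Q^jf$ converges $\mu$-almost surely.

\begin{proposition}[Ergodic Theorem]\label{prop:erg}
The shifts $\theta_t$ preserve $\Pa$. If $F\in L^1(\Pa)$, then for $\mu$-almost
all $\omega$
\[
\frac1n\sum_{j=0}^{n-1}F\circ\theta_j\to\Ea[F]\quad\PR_0^\omega\text{-a.s.},
\qquad\text{and}\qquad
\frac1n\sum_{j=0}^{n-1}\mean_0^\omega[F\circ\theta_j]\to\Ea[F].
\]
\end{proposition}

\begin{proof}
Let $f(\omega):=\mean_0^\omega[F]$. By the Markov property and \eqref{eq:transl},
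\begin{equation}\label{eq:markov}
\mean_0^\omega[F\circ\theta_t\mid X_s,\,s\le t]=f(\psi_t),\qquad
\mean_0^\omega[F\circ\theta_t]=Q_tf(\omega):=\int p_t^\omega(0,x)f(\tau_x\omega)\,dx.
\end{equation}
Since $p_t^{\tau_{-x}\omega}(0,x)=p_t^\omega(0,-x)$, stationarity and Proposition
\ref{prop:cons} give $\mean_\mu[Q_tf]=\mean_\mu[f]$. So $Q_t$ preserves $\mu$ and
$\theta_t$ preserves $\Pa$.

Suppose that $F$ is bounded and $F\circ\theta_1=F$. By \eqref{eq:markov} and
martingale convergence, $f(\psi_n)\to F$ $\Pa$-almost surely. Hence
$\Ea|f(\psi_1)-f(\psi_0)|=\Ea|f(\psi_{n+1})-f(\psi_n)|\to0$. As $p_1^\omega>0$,
we get $f(\tau_x\omega)=f(\omega)$ for almost every $(x,\omega)$. Then $f$ agrees
almost surely with the invariant function
$\operatorname{ess\,sup}_xf(\tau_x\omega)$, so $f$ and $F$ are almost surely
constant. Thus $\theta_1$ is ergodic.

For $F\in L^1(\Pa)$, Birkhoff's theorem now gives the first limit, almost surely
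and in $L^1(\Pa)$. The second limit therefore holds in $L^1(\mu)$, and it holds
almost surely by Hopf's theorem for $Q_1$.
\end{proof}

\section{Corrector and Martingale Part}\label{sec:corr}

\subsection{Construction of the corrector}

We use the classical projection, in the same Hilbert space as \cite{CD}. Let
$L^2(a)$ be the space of $V:\Omega\to\R^d$ with
$\|V\|_a^2:=\mean_\mu\langle aV,V\rangle<\infty$. It contains all bounded $V$,
and by the Cauchy--Schwarz inequality
\begin{equation}\label{eq:L1}
\mean_\mu|V|\le\mean_\mu[\lambda^{-1}]^{1/2}\|V\|_a,\qquad
\mean_\mu|aV|\le\mean_\mu[\Lambda]^{1/2}\|V\|_a.
\end{equation}
For $g:\Omega\to\R$ bounded and measurable and $\phi\in C_0^\infty(\R^d)$ put
\begin{equation}\label{eq:C}
f(\omega):=\int g(\tau_{-x}\omega)\phi(x)\,dx,\qquad
\nabla f(\omega):=\int g(\tau_{-x}\omega)\nabla\phi(x)\,dx,
\end{equation}
and let $\mathcal C$ be the linear span of these functions $f$. For
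$f\in\mathcal C$, both $f$ and $\nabla f$ are bounded, $\mean_\mu[\nabla f]=0$,
and $x\mapsto f(\tau_x\omega)$ is smooth with gradient $\nabla f(\tau_x\omega)$.

Let $U^k$ be the orthogonal projection in $L^2(a)$ of the unit vector $e_k$ onto
the closure of $\{\nabla f:f\in\mathcal C\}$. Set
\[
V^k:=e_k-U^k,\qquad\mathbf d_{ij}:=2\,\mean_\mu\langle aV^i,V^j\rangle,
\qquad V^\xi:=\sum_k\xi_kV^k\quad(\xi\in\R^d).
\]
By \eqref{eq:L1} we have $\mean_\mu[U^k]=0$, and then
\[
|\xi|^2=|\mean_\mu[V^\xi]|^2\le\mean_\mu[\lambda^{-1}]\,\|V^\xi\|_a^2
=\tfrac12\,\mean_\mu[\lambda^{-1}]\,\langle\D\xi,\xi\rangle .
\]
So $\D=[\mathbf d_{ij}]$ is positive definite.

\begin{proposition}\label{prop:corr}
After removal of an invariant null set, there is a measurable map
$\chi:\R^d\times\Omega\to\R^d$ with the following properties for every $\omega$.
The function $\chi(\cdot,\omega)$ is continuous, belongs to $H^1_{loc}$, vanishes
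at $0$, and $\nabla\chi^k(x,\omega)=U^k(\tau_x\omega)$. The components of
$y(x,\omega):=x-\chi(x,\omega)$ are harmonic for $a^\omega$. Finally,
\begin{equation}\label{eq:cocycle}
\chi(x+z,\omega)-\chi(x,\omega)=\chi(z,\tau_x\omega)\qquad\text{for all }x,z\in\R^d.
\end{equation}
\end{proposition}

\begin{proof}
Fix $k$ and choose $f_n\in\mathcal C$ with
$\sum_n\|\nabla f_n-U^k\|_a^2<\infty$. By Fubini's theorem and $(a.3)$, almost
surely $\nabla f_n(\tau_\cdot\omega)\to U^k(\tau_\cdot\omega)$ in $L^2_{loc}$. By
Poincar\'e's inequality, $f_n(\tau_\cdot\omega)$ minus its average on $B_1$ then
converges in $H^1_{loc}$ to a function $w$ with gradient $U^k(\tau_\cdot\omega)$.

For $f$ as in \eqref{eq:C}, orthogonality, \eqref{eq:L1} and stationarity give
\[
0=\mean_\mu\langle aV^k,\nabla f\rangle
=\mean_\mu\Bigl[g(\omega)\int\langle(aV^k)(\tau_x\omega),\nabla\phi(x)\rangle\,dx\Bigr].
\]
As $g$ is arbitrary, the inner integral vanishes almost surely. Using a countable
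dense family of test functions, we see that $x_k-w$ is almost surely harmonic.

The two almost sure properties just obtained are translation invariant. Where
they hold, take $w$ continuous by (F2) and set $\chi^k(\cdot,\omega):=w-w(0)$.
This is jointly measurable, since
\[
\chi^k(x,\omega)=\lim_{r\to0}\lim_{n\to\infty}
\fint_{B_r}\bigl(f_n(\tau_{x+z}\omega)-f_n(\tau_z\omega)\bigr)dz .
\]
As functions of $z$, the two sides of \eqref{eq:cocycle} are continuous, vanish
at $0$ and have the same gradient, so they are equal.
\end{proof}

\subsection{The martingale part}

We use the martingale central limit theorem in the following form
\cite[Theorem 7.1.4]{EK}. If continuous $\R^d$-valued local martingales start at
$0$ and their covariation matrices converge in probability to $t\D$ for each $t$,
then they converge in law to a Brownian motion with covariance $\D$.

\begin{proposition}\label{prop:mart}
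For $\mu$-almost all $\omega$, the process $M_t:=y(X_t,\omega)$ is a continuous
square integrable $\PR_0^\omega$-martingale, and assertions (i) and (ii) of
Theorem \ref{thm:main} hold with $M$ in place of $X$.
\end{proposition}

\begin{proof}
Fix $\xi\in\R^d$ and put $S_t:=2\int_0^t\langle aV^\xi,V^\xi\rangle(\psi_s)\,ds$.
Let $\Omega_\xi$ be the set of $\omega$ for which $\langle\xi,M\rangle$ is a
$\PR_0^\omega$-local martingale with quadratic variation $S$. This set is
measurable, since after stopping the property amounts to countably many
identities between expectations. Apply (F3) to the harmonic function
$\langle\xi,y(\cdot,\omega)\rangle$. In view of \eqref{eq:transl} and
\eqref{eq:cocycle}, it says that $\tau_x\omega\in\Omega_\xi$ for almost every
$x$. By Fubini's theorem and stationarity, $\mu(\Omega_\xi)=1$.

We have $S_n=\sum_{j<n}S_1\circ\theta_j$ and
$\Ea[S_1]=\langle\D\xi,\xi\rangle$. Since $S$ is nondecreasing, Proposition
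\ref{prop:erg} gives, for almost all $\omega$,
\[
S_t/t\to\langle\D\xi,\xi\rangle\quad\PR_0^\omega\text{-a.s.},\qquad
\mean_0^\omega[S_t]/t\to\langle\D\xi,\xi\rangle .
\]
In particular $\mean_0^\omega[S_t]<\infty$ for all $t$. So $\langle\xi,M\rangle$
is a square integrable martingale, with second moment $\mean_0^\omega[S_t]$ at
time $t$. Take $\xi=e_i\pm e_j$ and polarize. The second limit gives (i), and the
first gives (ii) by the martingale central limit theorem.
\end{proof}

\section{Proof of the Invariance Principle}\label{sec:proof}

We first bound the corrector between two good points. For $0\le g\in L^1(\mu)$
let $g^*(\omega):=\sup_{r>0}\fint_{B_r}g(\tau_x\omega)\,dx$. Wiener's maximal
inequality \cite{Wi,Kr} states that $\mu(g^*>s)\le C_d\,\mean_\mu[g]/s$ for all
$s>0$, with $C_d$ depending only on $d$.

\begin{lemma}\label{lem:good}
For every $\delta>0$ there are $G\in\mathcal G$ with $\mu(G)\ge1-\delta$ and
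$K<\infty$ such that
\[
|\chi(x,\omega)|\le K+\delta|x|\qquad\text{whenever }\omega\in G
\text{ and }\tau_x\omega\in G.
\]
\end{lemma}

\begin{proof}
For $f=(f^1,\dots,f^d)\in\mathcal C^d$ put
\[
g:=\Bigl(\sum_k|U^k-\nabla f^k|^2\Bigr)^{1/2},\qquad G:=\{g^*\le2^{-d-2}\delta\}.
\]
By \eqref{eq:L1} we can choose $f$ so that $\mean_\mu[g]$ is as small as we wish,
and then $\mu(G)\ge1-\delta$ by Wiener's inequality. The function
$u(x):=\chi(x,\omega)-f(\tau_x\omega)$ satisfies
$\mathcal M\nabla u(x)=g^*(\tau_x\omega)$ for every $x$. If $\omega$ and
$\tau_x\omega$ are in $G$, Lemma \ref{lem:twopoint} gives
$|u(x)-u(0)|\le\delta|x|$. Take $K:=2\sup|f|$.
\end{proof}

Next we bound the corrector during one excursion.

\begin{lemma}\label{lem:Z}
For $G\in\mathcal G$ define
\[
T:=\inf\{n\in\{1,2,\dots\}:\psi_n\in G\},\qquad
Z:=1_G(\omega)\sup_{t\le T}|\chi(X_t,\omega)| .
\]
Then $\Ea[Z^2]<\infty$.
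\end{lemma}

\begin{proof}
Let $v_R(\omega):=\mean_0^\omega[Z^2;\,T<\sigma_{B_R}]$. Fix $\omega$ and put
$A:=\{x:\tau_x\omega\in G\}$. By \eqref{eq:transl} and \eqref{eq:cocycle},
\[
v_R(\tau_x\omega)=1_A(x)\,\mean_x^\omega\Bigl[\sup_{t\le T_A}
|\chi(X_t,\omega)-\chi(x,\omega)|^2;\ T_A<\sigma_{B_R(x)}\Bigr].
\]
Since $B_R(x)\subset B_{2R}$ for $x\in B_R$, Lemma \ref{lem:excursion} yields
\[
\int_{B_R}v_R(\tau_x\omega)\,dx
\le18\int_{B_{2R}}\sum_k\langle aU^k,U^k\rangle(\tau_x\omega)\,dx .
\]
Taking expectations, we get $\mean_\mu[v_R]\le18\cdot2^d\sum_k\|U^k\|_a^2$ for
every $R$. By Poincar\'e's recurrence theorem for $\theta_1$, we have $T<\infty$
$\Pa$-almost surely on $\{\omega\in G\}$. As the paths are continuous,
$\mean_\mu[v_R]$ increases to $\Ea[Z^2]$ when $R\to\infty$.
\end{proof}

\begin{proposition}[Sublinearity along the path]\label{prop:path}
The limit \eqref{eq:goal} holds.
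\end{proposition}

\begin{proof}
By monotonicity it is enough to show that, along the integers,
\[
\ell(\omega):=\limsup_{n\to\infty}\frac1n\,
\mean_0^\omega\Bigl[\sup_{s<n}|\chi(X_s,\omega)|^2\Bigr]
\]
vanishes almost surely. Fix $\delta\in(0,1/2]$. Take $G$ and $K$ from Lemma
\ref{lem:good}, and the corresponding $T$ and $Z$ from Lemma \ref{lem:Z}.

Let $\omega\in G$ and $s<n$. Let $j$ be the largest integer in $[0,s]$ with
$\psi_j\in G$, which exists because $\psi_0=\omega$. Then $s-j<T\circ\theta_j$,
so by \eqref{eq:cocycle}
\[
|\chi(X_s,\omega)-\chi(X_j,\omega)|=|\chi(X_s-X_j,\psi_j)|\le Z\circ\theta_j .
\]
Since $X_j=M_j+\chi(X_j,\omega)$, Lemma \ref{lem:good} gives
$|\chi(X_j,\omega)|\le K+\delta|M_j|+\frac12|\chi(X_j,\omega)|$, that is,
\[
|\chi(X_j,\omega)|\le2K+2\delta|M_j| .
\]
For a positive integer $L$ we have $Z\le L+Z1_{\{Z>L\}}$. Combining the three
bounds,
\[
\sup_{s<n}|\chi(X_s,\omega)|^2\le3(2K+L)^2+12\,\delta^2\sup_{s\le n}|M_s|^2
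+3\sum_{j=0}^{n-1}\bigl(Z^21_{\{Z>L\}}\bigr)\circ\theta_j .
\]
Take $\mean_0^\omega$ and divide by $n$. Apply Doob's inequality and Proposition
\ref{prop:mart} to the second term, and Proposition \ref{prop:erg} to the third.
For almost all $\omega\in G$ and all $L$ we obtain
\[
\ell(\omega)\le48\,\delta^2\tr\D+3\,\Ea[Z^2;Z>L].
\]
The last term tends to $0$ as $L\to\infty$, by Lemma \ref{lem:Z}. Hence
$\mu(\ell>48\,\delta^2\tr\D)\le\mu(\Omega\setminus G)\le\delta$. Letting
$\delta\to0$ gives $\ell=0$ almost surely.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The diffusion is conservative by Proposition \ref{prop:cons}, and we saw in
Section \ref{sec:corr} that $\D$ is positive definite. Fix $\omega$ for which
Propositions \ref{prop:mart} and \ref{prop:path} hold, and recall that
$X_t-M_t=\chi(X_t,\omega)$.

Write $\|\cdot\|$ for the norm of $L^2(\PR_0^\omega)$. Then $\|M_t\|=O(\sqrt t)$
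and $\|X_t-M_t\|=o(\sqrt t)$, so
\[
\bigl|\mean_0^\omega[X^i_tX^j_t]-\mean_0^\omega[M^i_tM^j_t]\bigr|
\le2\|M_t\|\,\|X_t-M_t\|+\|X_t-M_t\|^2=o(t).
\]
Thus (i) passes from $M$ to $X$. Moreover, for every $t_0>0$, \eqref{eq:goal}
gives
\[
\lim_{\epsilon\to0}\mean_0^\omega\Bigl[\sup_{t\le t_0}
|\epsilon X_{t/\epsilon^2}-\epsilon M_{t/\epsilon^2}|^2\Bigr]=0 .
\]
So the two rescaled processes have the same limit in law, which proves (ii).
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{An} S. Andres, Homogenization theory of random walks in degenerate
random environment, arXiv:2504.06690.

\bibitem{ADS} S. Andres, J.-D. Deuschel, M. Slowik, Invariance principle for the
random conductance model in a degenerate ergodic environment, Ann. Probab. 43
(2015).

\bibitem{AAKT} S. Armstrong, B. Avelin, T. Kuusi, A. Turpeinen, Coarse
ellipticity and De Giorgi--Nash--Moser theory in the optimal range,
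arXiv:2610.11879.

\bibitem{Ar} D. G. Aronson, Non-negative solutions of linear parabolic equations,
Ann. Scuola Norm. Sup. Pisa 22 (1968).

\bibitem{BM} M. Ba, P. Mathieu, A Sobolev inequality and the individual
invariance principle for diffusions in a periodic potential, SIAM J. Math. Anal.
47 (2015).

\bibitem{BBT} M. Barlow, K. Burdzy, \'A. Tim\'ar, Comparison of quenched and
annealed invariance principles for random conductance model, Probab. Theory
Related Fields 164 (2016).

\bibitem{BS1} P. Bella, M. Sch\"affner, Quenched invariance principle for random
walks among random degenerate conductances, Ann. Probab. 48 (2020).

\bibitem{BS2} P. Bella, M. Sch\"affner, Local boundedness and Harnack inequality
for solutions of linear nonuniformly elliptic equations, Comm. Pure Appl. Math.
74 (2021).

\bibitem{BB} N. Berger, M. Biskup, Quenched invariance principle for simple
random walk on percolation clusters, Probab. Theory Related Fields 137 (2007).

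\bibitem{Bi} M. Biskup, Recent progress on the random conductance model, Probab.
Surv. 8 (2011).

\bibitem{BCKW} M. Biskup, X. Chen, T. Kumagai, J. Wang, Quenched invariance
principle for a class of random conductance models with long-range jumps, Probab.
Theory Related Fields 180 (2021).

\bibitem{BP} M. Biskup, T. M. Prescott, Functional CLT for random walk among
bounded random conductances, Electron. J. Probab. 12 (2007).

\bibitem{BH} B. Bojarski, P. Haj\l asz, Pointwise inequalities for Sobolev
functions and some applications, Studia Math. 106 (1993).

\bibitem{CD} A. Chiarini, J.-D. Deuschel, Invariance principle for symmetric
diffusions in a degenerate and unbounded stationary and ergodic random medium,
Ann. Inst. Henri Poincar\'e Probab. Stat. 52 (2016), arXiv:1410.4483.

\bibitem{EK} S. N. Ethier, T. G. Kurtz, Markov Processes: Characterization and
Convergence, Wiley, 1986.

\bibitem{FK} A. Fannjiang, T. Komorowski, A martingale approach to homogenization
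of unbounded random flows, Ann. Probab. 25 (1997).

\bibitem{FOT} M. Fukushima, Y. Oshima, M. Takeda, Dirichlet Forms and Symmetric
Markov Processes, de Gruyter, 1994.

\bibitem{GT} D. Gilbarg, N. S. Trudinger, Elliptic Partial Differential Equations
of Second Order, Springer, 2001.

\bibitem{Ho} E. Hopf, The general temporally discrete Markoff process, J.
Rational Mech. Anal. 3 (1954).

\bibitem{Ic} K. Ichihara, Some global properties of symmetric diffusion
processes, Publ. Res. Inst. Math. Sci. 14 (1978).

\bibitem{Ka} M. Kac, On the notion of recurrence in discrete stochastic
processes, Bull. Amer. Math. Soc. 53 (1947).

\bibitem{Ko} S. M. Kozlov, The method of averaging and walks in inhomogeneous
environments, Russian Math. Surveys 40 (1985).

\bibitem{Kr} U. Krengel, Ergodic Theorems, de Gruyter, 1985.

\bibitem{LZ} T. J. Lyons, W. Zheng, A crossing estimate for the canonical process
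on a Dirichlet space and a tightness result, Ast\'erisque 157--158 (1988).

\bibitem{Ma} P. Mathieu, Quenched invariance principles for random walks with
random conductances, J. Stat. Phys. 130 (2008).

\bibitem{Os} H. Osada, Homogenization of diffusion processes with random
stationary coefficients, Lecture Notes in Math. 1021, Springer, 1983.

\bibitem{PV} G. C. Papanicolaou, S. R. S. Varadhan, Boundary value problems with
rapidly oscillating random coefficients, in: Random Fields (Esztergom, 1979),
North-Holland, 1981.

\bibitem{Wi} N. Wiener, The ergodic theorem, Duke Math. J. 5 (1939).

\end{thebibliography}
\end{document}
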